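\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.4in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{On logarithmic fluctuations of the stochastic fractional heat equation and of long-range directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{5in}
\footnotesize\textbf{Abstract:}
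We show that the fluctuation exponent of the stochastic fractional heat equation on $\R$ with linear multiplicative white noise is zero, for every order $a\in\;]1,2[$ and every skewness. For flat initial data, $\log u(t,x)$ differs from a linear function of $t$ by $O(\log t)$ in every $L^p$, and this order cannot be improved. The exponent is $1/3$ when $a=2$. The same bound holds for lattice directed polymers whose steps have a power-law tail, in every dimension and at every temperature. In particular, no finite number of moments of the steps suffices for KPZ fluctuations. As applications, we show that the moment Lyapunov exponents are linear up to order $1/(1+a)$, and that the high temperature and long time limits need not commute for walks with finite variance. One step of the proof resembles the comparison and restart argument used by Chen and Kim \cite{CK} for strict positivity.
\end{minipage}
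\end{center}

\section{Introduction}

The {\it fluctuation exponent} of a directed polymer is the number $\chi$ for which the logarithm of the partition function at time $t$ deviates from its mean by about $t^\chi$. For the Kardar-Parisi-Zhang (KPZ) equation and for several solvable models in one space dimension, $\chi=1/3$; see \cite{ACQ,BQS,Sep}. General concentration arguments give $\chi\le 1/2$; see \cite{CH,CSY}, and \cite{AZ} for a logarithmic improvement.

We will determine $\chi$ for the equation
\begin{equation}\label{E:SHE}
\left(\frac{\partial}{\partial t}-{}_xD^a_\delta\right)u(t,x)=\lambda\,u(t,x)\,\dot W(t,x),\qquad t>0,\ x\in\R .
\end{equation}
Here $\dot W$ is space-time white noise, and ${}_xD^a_\delta$ is the stable generator with Fourier symbol $-|\xi|^ae^{-i\delta\pi\,\mathrm{sgn}(\xi)/2}$. Throughout,
\[
a\in\;]1,2[\,,\qquad |\delta|\le 2-a,\qquad \lambda\ne0 .
\]
In the excluded case $a=2$, $\log u$ is the Hopf-Cole solution of the KPZ equation. Chen and Dalang \cite{CD} constructed solutions to \eqref{E:SHE} from measure-valued initial data. Chen and Kim \cite{CK}, extending Mueller's theorem \cite{Mu}, proved that these solutions obey a comparison principle and have negative moments of all orders. Their constants depend on the time horizon, and they do not consider long time fluctuations.

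The lattice counterpart of \eqref{E:SHE} is the {\it long-range directed polymer} of Comets \cite{Com}. Let $S$ be a random walk on $\Z^d$ started at $0$, whose step distribution $q$ satisfies, for some $\alpha>0$,
\begin{equation}\label{E:q}
c\,\br{x}^{-d-\alpha}\le q(x)\le C\,\br{x}^{-d-\alpha},\qquad \br{x}:=1+|x|,
\end{equation}
where $|\cdot|$ is the supremum norm. Let $\omega(n,x)$ be i.i.d.\ random variables with $\E e^{s\omega}<\infty$ for all $s\in\R$. The partition function at inverse temperature $\beta>0$ is
\[
\mathsf Z_n:=\mathbf E^S\Big[\exp\Big(\beta\sum_{i=1}^n\omega(i,S_i)\Big)\Big],
\]
where only the walk is averaged. For $d=1$, Caravenna, Sun and Zygouras \cite{CSZ} obtained \eqref{E:SHE} as a weak disorder limit for walks attracted to an $a$-stable law. For walks with finite variance they obtained the equation with $a=2$, as Alberts, Khanin and Quastel \cite{AKQ} had for the simple walk. Bates \cite{Ba} proved endpoint localization for general walks, and Nakajima \cite{Nj} proved concentration estimates for steps with stretched exponential tails.

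The closest earlier work is by Wei \cite{Wei}. For heavy-tailed walks in a one-dimensional Gaussian environment, he showed that the polymer travels a distance of order at least $n/(\log n)^2$. He used the fact that a long jump has only a logarithmic cost, and we use it too. To our knowledge, no upper bound on $\chi$ below $1/2$ was known for \eqref{E:SHE}, or for the model \eqref{E:q} at low temperature.

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$.

\begin{theorem}[Logarithmic fluctuations]\label{T:SHE}
Let $\theta=1/(1+a)$. There is a constant $\f=-c_{a,\delta}|\lambda|^{2a/(a-1)}<0$ with the following property. Let $V_t$ be either $u(t,x)$, where the initial function lies between two positive constants, or $\int_\R u(t,x)\,\ud x$, where the initial measure is the Dirac mass at $0$. Then:

\noindent(1) For all $t\ge2$ and $s>0$,
\[
\E\big[(e^{-\f t}V_t)^\theta\big]\le C,\qquad \E\big[(e^{-\f t}V_t)^{-s}\big]\le C_s\,t^{48s}.
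\]
(2) For all $t\ge 2$ and $p\ge1$, $\|\log V_t-\f t\|_p\le C_p\log t$. In particular,
\[
\mathrm{Var}(\log V_t)\le C(\log t)^2 .
\]
(3) For some $c>0$ and all large $T$, $\ \sup_{2\le t\le T}\,(\f t-\E\log V_t)\ge c\log T$.
\end{theorem}

For the solution $v$ of $\partial_tv=\frac12\partial_x^2v+v\dot W$ started from the Dirac mass at $0$, Das and Tsai \cite{DT} proved that
\begin{equation}\label{E:DT}
\lim_{t\to\infty}\frac1t\log\E[v(t,0)^s]=\frac{s^3-s}{24}\qquad\text{for all $s>0$.}
\end{equation}
For $a<2$ the Lyapunov exponents of small positive order freeze instead, much as for polymers on trees \cite{DS}.

\begin{corollary}
In Theorem \ref{T:SHE}, $\lim_{t\to\infty}t^{-1}\log\E[V_t^s]=s\f$ for all real $s\le 1/(1+a)$.
\end{corollary}

\begin{proof}
The upper bound follows from part (1), with H\"older's inequality when $0<s<\theta$. The lower bound follows from part (2) and $\E[V_t^s]\ge\exp(s\,\E\log V_t)$.
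\end{proof}

On the lattice there is no restriction on $d$, $\alpha$ or $\beta$.

\begin{theorem}[Long-range polymers]\label{T:Poly}
Assume \eqref{E:q}. Let $\theta=d/(d+\alpha)$, $K=(5d+11)/\theta$ and $\f=\lim_n n^{-1}\E\log\mathsf Z_n$. For all $n\ge2$ and $s>0$,
\[
\E\big[(e^{-\f n}\mathsf Z_n)^\theta\big]\le 1,\qquad \E\big[(e^{-\f n}\mathsf Z_n)^{-s}\big]\le C_s\,n^{Ks}.
\]
Consequently, $\log\mathsf Z_n=\f n+O(\log n)$ almost surely and in every $L^p(\Omega)$, $p<\infty$. If moreover $\f<\log\E e^{\beta\omega}$, then $\max_{n\le N}(\f n-\E\log\mathsf Z_n)\ge c\log N$ for some $c>0$ and all large $N$.
\end{theorem}

Take $d=1$, a centered walk, and $\alpha$ as large as one likes. The model converges to the KPZ equation under weak disorder scaling, but it has $\chi=0$ at every fixed temperature. This difference is visible even in the free energy. The interchange of limits suggested in \cite{CSZ} was justified by Nakashima \cite{Na} for the simple walk. For an aperiodic walk with variance $\sigma^2$, it would give the value $-1/(24\sigma^2)$ in the next statement.

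\begin{corollary}
Let $d=1$ and $\alpha>2$. Suppose that $q$ has mean $0$ and variance $\sigma^2$, and that $\omega$ has mean $0$ and variance $1$. Then $F(\beta):=\f-\log\E e^{\beta\omega}$ satisfies
\[
\liminf_{\beta\to0}\frac{F(\beta)}{\beta^4}\ge-\frac1{24\sigma^2}\Big(1-\frac1{(1+\alpha)^2}\Big).
\]
\end{corollary}

\begin{proof}
Fix $t>0$ and let $n=\lfloor t\sigma^2\beta^{-4}\rfloor$. By \cite{CSZ}, $\mathsf Z_n/\E\mathsf Z_n$ converges in law to $\int v(t,y)\,\ud y$ as $\beta\to0$. Theorem \ref{T:Poly} gives $\E[(\mathsf Z_n/\E\mathsf Z_n)^\theta]\le e^{\theta F(\beta)n}$. By Fatou's lemma and Jensen's inequality,
\[
\theta t\sigma^2\liminf_{\beta\to0}\frac{F(\beta)}{\beta^4}\ge\log\int_0^1\E[v(t,y)^\theta]\,\ud y .
\]
The variable $v(t,y)$ has the law of $e^{-y^2/2t}v(t,0)$; see \cite{ACQ}. Now divide by $\theta t\sigma^2$ and apply \eqref{E:DT}.
\end{proof}

Our lower bounds concern the distance from $\f t$. We do not determine the exact order of the variance, nor the distance travelled by the polymer.

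\medskip
Both theorems follow from three results on products of random kernels. Let $\X$ be $\Z^d$ or $\R^d$, with counting or Lebesgue measure $\ud x$. Put $\X_+=\X\cap[0,\infty[^d$ and $Q_\ell=\X\cap[0,2^\ell[^d$. Kernels on $\X$ are multiplied by composition, and an empty product is the identity. For a kernel $A$ we write $A(x,B')=\int_{B'}A(x,y)\,\ud y$ and $A(B,B')=\int_BA(x,B')\,\ud x$.

\begin{definition}\label{D:LR}
For $n\ge1$, let $(\Delta_n^\ell)_{\ell\ge0}$ be i.i.d.\ families of nonnegative, jointly measurable random kernels, whose law is invariant under translations of $\X$. Set
\[
A_n^\ell=\sum_{j=0}^{\ell}\Delta_n^j,\qquad Z^\ell_{n',n}=A^\ell_{n'+1}\cdots A_n^\ell,\qquad Z_n^\ell=Z^\ell_{0,n},
\]
and omit the superscript when $\ell=\infty$. We call this a {\it long-range product of index $\kappa>d$} if the following hold for all $n$ and all finite $\ell$, with a single constant $C$.
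\begin{itemize}
\item[(H1)] $\Delta_1^\ell(x,y)=0$ if $|x-y|>2^\ell$. If the sets $B_1,B_2,\dots$ are at mutual distances greater than $2^{\ell+1}$, then the restrictions of $A_1^\ell$ to the sets $B_j\times\X$ are independent.
\item[(H2)] $\E\Delta_1^\ell(x,y)\le C2^{-\kappa\ell}$ for all $x,y$.
\item[(H3)] $\sup_{y\in\X_+}\E\big[(\br{y}^\kappa A_1(0,y))^{-s}\big]<\infty$ for every $s>0$.
\item[(H4)] $Z_n^\ell(\X,Q_0)$ is stochastically dominated by $C\,Z_n^\ell(Q_0,\X)$.
\end{itemize}
For such a product we put $U_n=Z_n(0,\X)$, $\theta=d/\kappa$ and $\f=\lim_n n^{-1}\E\log U_n$.
\end{definition}

\begin{theorem}\label{T:Up}
For every long-range product, $\E[(e^{-\f n}U_n)^\theta]\le1$ for all $n$.
\end{theorem}

\begin{theorem}\label{T:Low}
For every long-range product, $\E[(e^{-\f n}U_n)^{-s}]\le C_s\,n^{(5d+11)s/\theta}$ for all $n\ge1$ and $s>0$.
\end{theorem}

\begin{theorem}\label{T:Sharp}
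If a long-range product satisfies $\E U_1^2<\infty$ and $\f<\log\E U_1$, then $\max_{n\le N}(\f n-\E\log U_n)\ge c\log N$ for some $c>0$ and all large $N$.
\end{theorem}

Our restart step resembles a device in \cite{CK}, where it is adapted from \cite{Mu}. One restarts the equation from a simple profile lying below the solution, and a lower tail estimate bounds the price of the restart. We restart only three times, but our profile keeps the whole polynomial tail of the Green function. The solution then dominates a sum of independent copies with weights $j^{-1/\theta}$. The largest term of this sum turns a moment of order $\theta$ into a typical value. To bound that moment from below, we cut each path at its longest step. The cost of this step, raised to the power $\theta$, cancels the volume that the path can reach, up to a power of the time.

Section \ref{S:Pre} contains preliminaries. Theorems \ref{T:SHE} and \ref{T:Poly} are deduced in Sections \ref{S:SHE} and \ref{S:Poly}, with three technical lemmas left to the Appendix. Theorems \ref{T:Up}, \ref{T:Low} and \ref{T:Sharp} are proved in Sections \ref{S:Up}, \ref{S:Low} and \ref{S:Sharp}.

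\section{Notation and preliminaries}\label{S:Pre}

Fix a long-range product. The constants $C,c>0$ may change from line to line. They depend only on the law of the kernels and on their subscripts. For $z\in\Z^d$, let $Q_\ell(z)=2^\ell z+Q_\ell$. Summing (H2) over the levels allowed by (H1) gives
\begin{equation}\label{E:Mean}
\E A_1(x,y)\le \frac{C}{\br{x-y}^{\kappa}},\qquad
\E[A_1-A_1^\ell](x,y)\le \frac{C}{(2^\ell+|x-y|)^{\kappa}},\qquad
\E Z_n(x,\X)\le C^n .
\end{equation}

Let $0<\vartheta\le1$. We use Jensen's inequality in two ways.

{\it Gluing.} Let $\nu$ be a random finite measure on $\X$. Let $Y\ge0$ be an independent random field such that every $Y(x)$ has the law of $Y(0)$. Then
\begin{equation}\label{E:Glue}
\E\Big[\Big(\int Y\,\ud\nu\Big)^{\vartheta}\;\Big|\;\nu\Big]\ge\nu(\X)^\vartheta\,\E[Y(0)^\vartheta].
\end{equation}
The same argument with the logarithm shows that $\E\log U_n$ is superadditive. By (H3), $\E\log U_1\ge\int_{Q_0}\E\log A_1(0,y)\,\ud y>-\infty$. Together with \eqref{E:Mean}, this shows that $\f$ exists and is finite, and that
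\begin{equation}\label{E:Super}
\E\log U_n\le\f n\qquad\text{for all $n$.}
\end{equation}

{\it Cutting.} Consider the moment of order $\vartheta$ of an integral of a product of independent kernels. This moment does not decrease if a factor is replaced by a deterministic kernel that dominates its mean. We combine this with $(\sum x_i)^\vartheta\le\sum x_i^\vartheta$.

The next lemma is the restart step. Let $\pi(x,y)=\br{y-x}^{-\kappa}1_{\X_+}(y-x)$.

\begin{lemma}\label{L:Restart}
Let $I\subseteq\{1,\dots,N\}$, and let $\mathcal G$ be generated by the kernels at times outside $I$. Let $\widehat U$ be obtained from $U_N$ by replacing $A_n$ with $\pi$ for $n\in I$. Then, for $s>0$,
\[
\E[U_N^{-s}\mid\mathcal G]\le C_s^{|I|}\,\widehat U^{-s}
\qquad\text{and}\qquad
\E[U_N^{\theta}\mid\mathcal G]\ge c^{|I|}\,\widehat U^{\theta}.
\]
\end{lemma}

\begin{proof}
The variable $\widehat U$ is finite a.s., and we may work on $\{\widehat U>0\}$. The integrand defining $\widehat U$, divided by $\widehat U$, gives a $\mathcal G$-measurable probability measure $\widehat P$ on paths $0=x_0,x_1,\dots,x_N$. Since the kernels are nonnegative,
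\[
U_N\ge\widehat U\int\prod_{n\in I}\frac{A_n(x_{n-1},x_n)}{\pi(x_{n-1},x_n)}\,\ud\widehat P .
\]
Convexity of $r\mapsto r^{-s}$, independence and (H3) give the first bound. The second follows from $\E[U_N^\theta\mid\mathcal G]\ge1/\E[U_N^{-\theta}\mid\mathcal G]$.
\end{proof}

For $\vartheta\in\;]\theta,1]$ and $0\le\ell\le\infty$, define
\begin{equation}\label{E:h}
\zeta:=\sum_{z\in\Z^d}\br{z}^{-\kappa\vartheta}\le\frac{C}{\vartheta-\theta},\qquad
h_\ell(n):=\sum_{z\in\Z^d}\E\big[Z_n^\ell(Q_0,Q_0(z))^\vartheta\big].
\end{equation}
Sums of this kind were used by Comets and Vargas \cite{CV} to bound the free energy.

\begin{lemma}\label{L:Sub}
There is $C_1\ge1$, depending only on $d$, $\kappa$ and the constant in (H2), such that the sequence $H_\ell(0):=1$, $H_\ell(n):=C_1\zeta\,h_\ell(n-1)$ for $n\ge 1$, satisfies $H_\ell(n+n')\le H_\ell(n)H_\ell(n')$.
\end{lemma}

\begin{proof}
Let $n,n'\ge1$. Cut $Z^\ell_{n+n'-1}$ at its $n$th factor. By \eqref{E:Mean}, the mean of that factor is at most $C\br{z-z'}^{-\kappa}$ on $Q_0(z)\times Q_0(z')$. Hence $h_\ell(n+n'-1)$ is at most
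\[
C\sum_{z,z',z''}\E\big[Z^\ell_{n-1}(Q_0,Q_0(z))^\vartheta\big]\,\br{z-z'}^{-\kappa\vartheta}\,\E\big[Z^\ell_{n'-1}(Q_0(z'),Q_0(z''))^\vartheta\big].
\]
By translation invariance, this equals $C\zeta\,h_\ell(n-1)h_\ell(n'-1)$.
\end{proof}

\section{Proof of Theorem \ref{T:SHE}}\label{S:SHE}

Let $G(t,x)=t^{-1/a}G(1,t^{-1/a}x)$ be the Green function of \eqref{E:SHE}. The stable density $G(1,\cdot)$ is continuous, strictly positive and $O(|x|^{-1-a})$. On at least one side it is asymptotic to a positive multiple of $|x|^{-1-a}$; see \cite{Zo}. After reflecting space if necessary,
\begin{equation}\label{E:G}
G(t,x)\le Cg(t,x),\qquad G(1,y)\ge c\,g(1,y)\ \text{ for $y\ge0$},\qquad g(t,x):=t^{-1/a}\wedge\frac{t}{|x|^{1+a}} .
\end{equation}

Let $\mathcal Z(r,x;t,y)$ be the solution started at time $r$ from the Dirac mass at $x$. Picard iteration gives its Wiener chaos expansion
\begin{equation}\label{E:Chaos}
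\mathcal Z(r,x;t,y)=\sum_{k\ge0}\lambda^k\int_{r<t_1<\dots<t_k<t}\int_{\R^k}f_k\,\prod_{i=1}^kW(\ud t_i,\ud z_i),
\end{equation}
where $f_k=\prod_{i=0}^kG(t_{i+1}-t_i,z_{i+1}-z_i)$, $(t_0,z_0)=(r,x)$ and $(t_{k+1},z_{k+1})=(t,y)$. We use two standard consequences of this expansion. The kernels $\mathcal Z$ satisfy the Chapman-Kolmogorov equation. Also, for bounded initial data, $u(t,y)=\int u(0,x)\mathcal Z(0,x;t,y)\,\ud x$.

\medskip\noindent{\bf Step 1.} We show that the kernels $A_n(x,y)=\mathcal Z(n-1,x;n,y)$ come from a long-range product with $\X=\R$ and $\kappa=1+a$.

Let $X$ be the stable process with transition density $G(t,y-x)$. Let $\mathbf P_{x,y}$ be the law of its bridge from $x$ to $y$ on $[0,1]$, multiplied by $G(1,y-x)$. For a Borel set $\Gamma$ of paths, let $f_k^\Gamma$ be the density of $(X_{t_1},\dots,X_{t_k})$ under the restriction of $\mathbf P_{x,y}$ to $\Gamma$, with $f_0^\Gamma=\mathbf P_{x,y}(\Gamma)$. Then $0\le f_k^\Gamma\le f_k$. Define $A_\Gamma(x,y)$ by \eqref{E:Chaos} on $[0,1]$ with $f_k^\Gamma$ in place of $f_k$. The series converges in $L^2(\Omega)$ by Lemma \ref{A:L2}, and its sum is nonnegative by Lemma \ref{A:FK}. It is countably additive in $\Gamma$ and has mean $\mathbf P_{x,y}(\Gamma)$.

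Let $\Gamma_0$ be the set of paths whose range has diameter at most $1$. For $\ell\ge1$, let $\Gamma_\ell$ be the set of paths with diameter in $]2^{\ell-1},2^\ell]$. Take for $\Delta_1^\ell$ a nonnegative, jointly measurable version of $A_{\Gamma_\ell}$, and define $\Delta_n^\ell$ by shifting the noise in time. Then $\sum_\ell\Delta_n^\ell$ is a version of $A_n$.

The variable $\Delta_1^\ell(x,y)$ vanishes if $|x-y|>2^\ell$, and it depends only on the noise in $[0,1]\times[x-2^\ell,x+2^\ell]$. This gives (H1).

Condition (H2) is clear for $\ell=0$. Let $\ell\ge1$ and $R=2^{\ell-1}$. If $|y-x|\ge R/4$, then $\mathbf P_{x,y}$ has total mass at most $CR^{-1-a}$. Otherwise, let $\tau$ be the exit time from $[x-R/2,x+R/2]$. Since $|y-X_\tau|\ge R/4$, the strong Markov property and \eqref{E:G} give
\[
\mathbf P_{x,y}(\Gamma_\ell)\le\mathbf P_{x,y}(\tau<1)=\mathbf E_x\big[G(1-\tau,y-X_\tau);\,\tau<1\big]\le CR^{-1-a}.
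\]
Thus (H2) holds, with a constant that does not depend on $\lambda$.

Condition (H3) is Lemma \ref{A:Neg}. For (H4), note that the map $(t,z)\mapsto(1-t,-z)$ preserves the law of the noise and the diameter of a path, and carries $\mathbf P_{x,y}$ to $\mathbf P_{-y,-x}$. So the kernels $A_1^\ell(x,y)$ and $A_1^\ell(-y,-x)$ have the same law. It follows that $Z_n^\ell(\R,Q_0)$ has the law of $Z_n^\ell(Q_0,\R)$.

\medskip\noindent{\bf Step 2.} We show that $\f<0$, by the fractional moment method of \cite{CV,La}. Take $\vartheta=1/2>\theta$ in \eqref{E:h}. Fix $\ell$, and let $J=[-2^\ell,2^\ell+1]$ and $\xi=|J|^{-1/2}W([0,1]\times J)$. The paths contributing to $A_1^\ell(Q_0,\R)$ stay in $J$, so Lemma \ref{A:FK} gives
\[
\E[A_1^\ell(Q_0,\R)\mid\xi]\le\exp\big(\lambda\xi|J|^{-1/2}-\lambda^2/(2|J|)\big).
\]
By Jensen's inequality and \eqref{E:Mean},
\[
\E\big[A_1(Q_0,\R)^{1/2}\big]\le e^{-\lambda^2/(8|J|)}+C2^{-a\ell/2},
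\]
with $C$ independent of $\lambda$. As $\ell$ is arbitrary, each term of $h_\infty(1)$ tends to $0$ when $|\lambda|\to\infty$. The term indexed by $z$ is at most $C\br{z}^{-(1+a)/2}$, which is summable. Hence $H_\infty(2)<1$ for large $|\lambda|$, and $h_\infty(2n-1)$ decays exponentially by Lemma \ref{L:Sub}. On the other hand, by \eqref{E:Glue},
\[
h_\infty(n)\ge\E[Z_n(Q_0,\R)^{1/2}]\ge\E[U_n^{1/2}]\ge\exp\big(\tfrac12\E\log U_n\big).
\]
Therefore $\f<0$ for large $|\lambda|$. Step 3 extends this to all $\lambda\neq0$.

\medskip\noindent{\bf Step 3.} For real $t$, put $U_t=\int\mathcal Z(0,0;t,y)\,\ud y$. This is a martingale with mean one. For $n\le t\le n+1$, we therefore have $\E U_t^\theta\le\E U_n^\theta$ and $\E U_t^{-s}\le\E U_{n+1}^{-s}$. Since $16/\theta<48$, Theorems \ref{T:Up} and \ref{T:Low} give part (1) for $V_t=U_t$. Markov's inequality then yields
\begin{equation}\label{E:Tail}
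P\big(|\log U_t-\f t|>48\log t+r\big)\le Ce^{-\theta r},\qquad r\ge0,
\end{equation}
which proves part (2).

For $b>0$, the field $u(bt,b^{1/a}x)$ solves \eqref{E:SHE} with $\lambda$ replaced by $\lambda b^{(a-1)/(2a)}$. Thus $\f$ is proportional to $|\lambda|^{2a/(a-1)}$, and it is negative for every $\lambda\ne0$. Also $\E U_1^2<\infty$, by Lemma \ref{A:L2} and Minkowski's inequality. Part (3) now follows from Theorem \ref{T:Sharp}.

Finally, the symmetry used for (H4) shows that $u(t,x)$ has the law of $U_t$ when $u(0,\cdot)\equiv1$. Initial functions between two positive constants are covered by linearity and the comparison principle. \qed

\section{Proof of Theorem \ref{T:Poly}}\label{S:Poly}

Let $\X=\Z^d$, $\kappa=d+\alpha$ and $A_n(x,y)=q(y-x)e^{\beta\omega(n,y)}$, so that $U_n=\mathsf Z_n$. Let $A_n^\ell$ be the restriction of $A_n$ to $|y-x|\le2^\ell$; this determines the kernels $\Delta_n^\ell$. Conditions (H1)--(H3) follow at once from \eqref{E:q} and the assumptions on $\omega$.

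For (H4), note that $Q_0=\{0\}$ and that $Z_n^\ell(\X,Q_0)$ is a sum over paths $x_0,\dots,x_n$ with $x_n=0$. Summing over $x_0$ produces a factor at most $1$. Put $y_i=-x_{n+1-i}$ for $1\le i\le n$. Then $y_1=0$, and the increments of $y$ are those of $x_1,\dots,x_n$ in reverse order. So the remaining sum, multiplied by $q(0)$, has the law of the contribution to $Z_n^\ell(0,\X)$ of paths whose first step is $0$. This proves (H4) with $C=1/q(0)$.

Theorems \ref{T:Up}, \ref{T:Low} and \ref{T:Sharp} now apply. The $L^p$ bound follows as in \eqref{E:Tail}, and the almost sure bound follows from the same tail estimate by the Borel-Cantelli lemma. \qed

\section{Proof of Theorem \ref{T:Up}}\label{S:Up}

Multiplying all kernels by $e^{-\f}$ preserves Definition \ref{D:LR}. {\it In Sections \ref{S:Up}--\ref{S:Sharp} we assume that $\f=0$.} For integers $\ell,n\ge0$, set
\begin{equation}\label{E:bm}
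b_\ell(n):=\E\Big[\big(2^{-\kappa\ell}Z_n^\ell(Q_\ell,\X)\big)^\theta\Big],\qquad
m_\ell(n):=\E\big[Z_n^\ell(Q_0,\X)^\theta\big].
\end{equation}
The factor $2^{-\kappa\ell}$ is the price of spreading over $Q_\ell$ in one step. The next lemma converts these moments into a lower bound for $U_N$.

\begin{lemma}\label{L:Select}
Let $N=n_0+n_1+n_2+3$, with $n_0,n_1,n_2\ge0$. For all $\ell\ge0$ and $s>0$,
\[
b_\ell(n_0)\,m_\ell(n_1)\,m_\ell(n_2)\;\big(\E[U_N^{-s}]\big)^{\theta/s}\le C_sN^d .
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{L:Restart} with $I=\{1,\ n_0+2,\ n_0+n_1+3\}$. Let $\iota(x,y)=1_{Q_0}(y-x)$, so that $\pi\ge2^{-\kappa}\iota$. Put
\[
Y(x)=\Big[Z^\ell_{1,n_0+1}\ \iota\ Z^\ell_{n_0+2,n_0+n_1+2}\ \iota\ Z^\ell_{n_0+n_1+3,N}\Big](x,\X).
\]
Then $\widehat U\ge c\int_{\X_+}\br{x}^{-\kappa}Y(x)\,\ud x$.

List the points of $\{0,1,2,\dots\}^d$ as $z_1,z_2,\dots$ in order of nondecreasing norm, so that $|z_j|^d\le j$. Let
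\[
B_j=Q_\ell(4Nz_j),\qquad T_j=\Big(2^{-\kappa\ell}\int_{B_j}Y(x)\,\ud x\Big)^\theta .
\]
The variable $T_j$ involves only the rows $A_n^\ell(y,\cdot)$ with $y$ within distance $N2^\ell$ of $B_j$. These neighborhoods are at mutual distances at least $(2N-1)2^\ell>2^{\ell+1}$. By (H1), the $T_j$ are i.i.d. Their mean $\mu$ is finite, and two applications of \eqref{E:Glue} give
\[
\mu\ge b_\ell(n_0)\,m_\ell(n_1)\,m_\ell(n_2).
\]
We may assume that $\mu>0$. On $B_j$ we have $\br{x}\le CN2^\ell j^{1/d}$. Since $\kappa\theta=d$,
\[
\widehat U^\theta\ge cN^{-d}\,T_*,\qquad\text{where } T_*:=\sup_{j\ge1}\frac{T_j}{j}.
\]
Every nonnegative random variable $T$ satisfies $\sum_{j\ge1}P(T>j)\ge\E T-1$. Hence, for $r>0$,
\[
P\big(T_*\le\mu/r\big)\le\exp\Big(-\sum_{j\ge1}P\big(rT_1/\mu>j\big)\Big)\le e^{1-r}.
\]
It follows that $\E[\widehat U^{-s}]\le C_s(N^d/\mu)^{s/\theta}$. Lemma \ref{L:Restart} transfers this bound to $U_N$.
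\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Up}]
By \eqref{E:Super} and Jensen's inequality, $\E[U_N^{-1}]\ge1$. Since $m_\ell(0)=1$, Lemma \ref{L:Select} gives $b_\ell(n)\le C(n+3)^d$. By \eqref{E:Glue}, for every $k\ge1$,
\[
c_\ell\,\big(\E[Z_n^\ell(0,\X)^\theta]\big)^k\le b_\ell(kn)\le C(kn+3)^d .
\]
Letting $k\to\infty$ shows that $\E[Z_n^\ell(0,\X)^\theta]\le1$. The theorem follows by monotone convergence as $\ell\to\infty$.
\end{proof}

Lemma \ref{L:Restart} with $I=\{1\}$ gives $\E[U_{n+1}^\theta]\ge c\,m_\ell(n)$. Therefore
\begin{equation}\label{E:mBd}
m_\ell(n)\le C\qquad\text{for all $\ell$ and $n$.}
\end{equation}

\section{Proof of Theorem \ref{T:Low}}\label{S:Low}

We need one level $\ell$ at which all three moments in Lemma \ref{L:Select} are at least a negative power of $N$. Let $\vartheta\in\;]\theta,1]$. Write $\tilde b_\ell(n)$ and $\tilde m_\ell(n)$ for the quantities in \eqref{E:bm} with exponent $\vartheta$ in place of $\theta$. The constants in the next two lemmas do not depend on $\vartheta$.

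\begin{lemma}\label{L:Longest}
For all finite $\ell$ and all $n\ge1$,
\[
\tilde b_\ell(n)\le h_\ell(n)\le C(\ell+1)\,n^d\sum_{n_1+n_2=n-1}\tilde m_\ell(n_1)\,\tilde m_\ell(n_2).
\]
\end{lemma}

\begin{proof}
Splitting $Q_\ell$ and $\X$ into unit cubes gives $\tilde b_\ell(n)\le2^{(d-\kappa\vartheta)\ell}h_\ell(n)\le h_\ell(n)$.

For the second inequality, expand every factor of $Z_n^\ell$ into its levels. Classify the resulting terms by the largest level $j$ that occurs and the first time $i$ at which it occurs. This gives
\[
Z_n^\ell\le\sum_{j=0}^\ell\sum_{i=1}^nM_{i,j},\qquad M_{i,j}:=Z^j_{0,i-1}\,\Delta_i^j\,Z^j_{i,n}.
\]
By (H1), $M_{i,j}(Q_0,Q_0(z))=0$ unless $|z|\le n2^j$, which leaves at most $(3n2^j)^d$ values of $z$. For each of them, cut at the factor $\Delta_i^j$ and apply (H2) and (H4):
\begin{align*}
\E\big[M_{i,j}(Q_0,Q_0(z))^\vartheta\big]
&\le C2^{-\kappa\vartheta j}\;\E\big[Z^j_{i-1}(Q_0,\X)^\vartheta\big]\;\E\big[Z^j_{n-i}(\X,Q_0)^\vartheta\big]\\
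&\le C2^{-dj}\,\tilde m_\ell(i-1)\,\tilde m_\ell(n-i).
\end{align*}
The factors $2^{dj}$ and $2^{-dj}$ cancel when we sum over $z$. It remains to sum over $i$ and $j$.
\end{proof}

\begin{lemma}\label{L:Renewal}
There is $c_0>0$ such that, for all finite $\ell$ and all $\epsilon>0$,
\begin{equation}\label{E:Renewal}
\zeta\sum_{n\ge0}(n+1)^d\,e^{\epsilon(n+1)}\,\tilde b_\ell(n)\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
Expand $Z_N$ using $A_n=A_n^\ell+(A_n-A_n^\ell)$. Each term has the form $P_0R_1P_1\cdots R_kP_k$. Here every $R_i$ is a factor $A_n-A_n^\ell$, every $P_i$ has the law of $Z^\ell_{n_i}$, and $\sum_{i=0}^k(n_i+1)=N+1$. All these factors are independent.

By \eqref{E:Mean}, $\E R_i\le C2^{-\kappa\ell}\br{z-z'}^{-\kappa}$ on $Q_\ell(z)\times Q_\ell(z')$. After cutting at every $R_i$, the contribution of the term to $2^{-\kappa\ell}Z_N(Q_\ell,\X)$ becomes
\[
C^k\sum_{z_0',z_1,z_1',\dots,z_k,z_k'}\ \prod_{i=0}^k2^{-\kappa\ell}P_i\big(Q_\ell(z_i),Q_\ell(z_i')\big)\prod_{i=1}^k\br{z_i-z'_{i-1}}^{-\kappa},\qquad z_0=0 .
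\]
Given $z_i$, at most $(2n_i+1)^d$ values of $z_i'$ contribute. So the moment of order $\vartheta$ of this expression is at most $\prod_{i=0}^kw(n_i)$, where
\[
w(n):=C\zeta\,(2n+1)^d\,\tilde b_\ell(n).
\]
Suppose that $\sum_nw(n)e^{\epsilon(n+1)}\le1/2$. Summing over $k$ and $n_0,\dots,n_k$, we obtain
\[
\E\Big[\big(2^{-\kappa\ell}Z_N(Q_\ell,\X)\big)^\vartheta\Big]\le e^{-\epsilon(N+1)}\sum_{k\ge0}2^{-k-1}\le e^{-\epsilon N}.
\]
By \eqref{E:Glue}, the left side is at least $c_\ell\,\E[U_N^\vartheta]\ge c_\ell\exp(\vartheta\,\E\log U_N)$. This is $e^{-o(N)}$ because $\f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Low}]
Each $U_n$ has all negative moments, by Lemma \ref{L:Restart} with $I=\{1,\dots,n\}$. It is therefore enough to treat $U_{N+2}$ for large $N$. Take
\[
\vartheta=\theta+(1-\theta)/N,\qquad \epsilon=1/N,
\]
so that $\zeta\le CN$. For $Y\ge0$, H\"older's inequality gives $\E Y^\vartheta\le(\E Y^\theta)^{1-1/N}(\E Y)^{1/N}$. With \eqref{E:Mean} and \eqref{E:mBd}, this shows that for all $\ell$ and all $n\le N$,
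\begin{equation}\label{E:Holder}
\tilde b_\ell(n)\le C\,b_\ell(n)^{1-1/N},\qquad \tilde m_\ell(n)\le C\,m_\ell(n)^{1-1/N}\le C .
\end{equation}

\medskip\noindent{\bf Step 1.} We choose the level. Let $b_\ell^*=\max_{0\le n<N}b_\ell(n)$. Then
\[
b_0^*\ge b_0(0)=1,\qquad b_\ell^*\le C^N2^{-(\kappa-d)\theta\ell},\qquad b_\ell^*\le2^d\,b_{\ell+1}^* .
\]
The second bound comes from Jensen's inequality and \eqref{E:Mean}. The third holds because $Z_n^\ell(Q_\ell,\X)$ increases with $\ell$. Let $L$ be the largest $\ell$ for which $b_\ell^*\ge N^{-d-3}$. Then
\[
L\le CN,\qquad N^{-d-3}\le b_L^*\le2^dN^{-d-3}.
\]
Fix $n_0<N$ with $b_L(n_0)\ge N^{-d-3}$. By \eqref{E:Holder}, the terms with $n<N$ contribute at most
\begin{equation}\label{E:Short}
CN\cdot N^{d+1}\cdot N^{-d-3}=C/N
\end{equation}
to the left side of \eqref{E:Renewal} with $\ell=L$.

\medskip\noindent{\bf Step 2.} We claim that, if $N$ is large,
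\begin{equation}\label{E:Claim}
H_L(k+1)>N^{-2d-5}\qquad\text{for every $k\in\{1,\dots,N\}$.}
\end{equation}
Suppose that this fails for some $k$. Lemma \ref{L:Longest}, \eqref{E:Holder} and $h_L(0)=1$ give $h_L(n)\le CN^{d+2}$ for $0\le n\le N$. Hence $H_L(n)\le CN^{d+3}$ in the same range.

Let $n\ge N$, and put $r=\lfloor(n+1)/(N+1)\rfloor\ge1$. Division of $n+1$ by $k+1$ has quotient at least $r$ and remainder at most $N$. By Lemmas \ref{L:Longest} and \ref{L:Sub},
\[
\zeta\,\tilde b_L(n)\le H_L(n+1)\le CN^{d+3}N^{-(2d+5)r}.
\]
Each $r$ arises from $N+1$ values of $n$, and these satisfy $n+1\le4rN$. So the terms with $n\ge N$ contribute at most
\[
CN^{2d+4}\sum_{r\ge1}r^de^{4r}N^{-(2d+5)r}\le C/N
\]
to the left side of \eqref{E:Renewal}. Together with \eqref{E:Short}, this contradicts Lemma \ref{L:Renewal} once $N$ exceeds a constant that does not depend on $k$.

\medskip\noindent{\bf Step 3.} Apply \eqref{E:Claim} with $k=N-n_0$. It gives $h_L(k)\ge cN^{-2d-6}$. By Lemma \ref{L:Longest}, there are $n_1,n_2\ge0$ such that
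\[
n_1+n_2=k-1\qquad\text{and}\qquad \tilde m_L(n_1)\,\tilde m_L(n_2)\ge cN^{-3d-8}.
\]
Since $N^{1/(N-1)}$ is bounded, \eqref{E:Holder} implies that $m_L(n_1)m_L(n_2)\ge cN^{-3d-8}$. Now $n_0+n_1+n_2+3=N+2$, and Lemma \ref{L:Select} yields
\[
\big(\E[U_{N+2}^{-s}]\big)^{\theta/s}\le C_s\,N^d\,N^{d+3}\,N^{3d+8}=C_s\,N^{5d+11}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T:Sharp}}\label{S:Sharp}

We show that if $U_n$ were rarely small, it would reach a level that Theorem \ref{T:Up} forbids. The final step, a concavity bound at a first passage time, follows Junk \cite{Ju}.

Recall that $\f=0$, so that $\gamma:=\log\E U_1>0$. Let $D=\max_{0\le n\le N}(-\E\log U_n)\ge0$, and let $\mathcal F_n$ be generated by the kernels up to time $n$. Theorem \ref{T:Up} gives $\E\log^+U_n\le1/\theta$. Hence $\E\log^-U_n\le D+1/\theta$, and
\begin{equation}\label{E:Open}
P\big(U_n\ge e^{-2D-2/\theta}\big)\ge1/2\qquad\text{for $n\le N$.}
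\end{equation}

Given $\mathcal F_n$, the ratio $U_{n+k}/U_n$ is an average of variables with the law of $U_k$. Its conditional mean is $e^{\gamma k}$. By convexity and induction, its conditional second moment is at most $(\E U_1^2)^k$. Take $k=\lfloor c_1\log N\rfloor$ with $c_1>0$ small. For large $N$, the Paley-Zygmund inequality gives
\begin{equation}\label{E:Burst}
P\big(U_{n+k}\ge\tfrac12e^{\gamma k}U_n\mid\mathcal F_n\big)\ge\tfrac14e^{-Ck}\ge N^{-1/2}.
\end{equation}

Consider the $M=\lfloor N/k\rfloor$ times $n=0,k,\dots,(M-1)k$. Call such a time {\it good} if the event in \eqref{E:Open} occurs. The expected number of good times is at least $M/2$, so with probability at least $1/3$ there are at least $M/4$ of them. By successive conditioning, the probability that this happens while the event in \eqref{E:Burst} fails at every good time is at most $(1-N^{-1/2})^{M/4}$. This tends to $0$. Set
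\[
\Lambda=\tfrac12e^{\gamma k-2D-2/\theta},\qquad \tau=\min\{n:U_n\ge\Lambda\}.
\]
We have shown that $P(\tau\le N)\ge1/4$ for large $N$. By Theorem \ref{T:Up}, \eqref{E:Glue} and Jensen's inequality,
\[
1\ge\E[U_N^\theta]\ge\sum_{n=0}^N\E[U_n^\theta;\,\tau=n]\;\E[U_{N-n}^\theta]\ge\tfrac14\Lambda^\theta e^{-\theta D}.
\]
Thus $3D\ge\gamma k-C$, which is the assertion. \qed

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We use the notation of Section \ref{S:SHE}. The first lemma rests on the usual 3P inequality for stable kernels (see \cite{BJ}), which we reprove.

\begin{alemma}\label{A:L2}
The series \eqref{E:Chaos} converges in $L^2(\Omega)$, and $\E[A_1(x,y)^2]\le Cg(1,y-x)^2$.
\end{alemma}

\begin{proof}
Let $0<r<t$. One of $r$ and $t-r$ is at least $t/2$, and one of $|z|$ and $|y-z|$ is at least $|y|/2$. Hence $g(r,z)\wedge g(t-r,y-z)\le Cg(t,y)$. Since $\int g(r,z)^2\,\ud z=Cr^{-1/a}$,
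\[
\int_\R g(r,z)^2g(t-r,y-z)^2\,\ud z\le Cg(t,y)^2\big(r^{-1/a}+(t-r)^{-1/a}\big).
\]
Let $F_k(t,y)$ be the squared $L^2$ norm of $f_k$ for the endpoints $(0,0)$ and $(t,y)$. Then $F_0=G^2$, and $F_{k+1}$ is the space-time convolution of $F_k$ with $G^2$. By \eqref{E:G} and induction, $F_k(t,y)\le c_k\,t^{k(1-1/a)}g(t,y)^2$, where
\[
c_{k+1}=C\,c_k\int_0^1r^{k(1-1/a)}\big(r^{-1/a}+(1-r)^{-1/a}\big)\,\ud r .
\]
The integral tends to $0$ as $k\to\infty$. So $\sum_k\lambda^{2k}c_k\,t^{k(1-1/a)}$ is finite for all $\lambda$ and $t$.
\end{proof}

\begin{alemma}\label{A:FK}
Let $e_1,\dots,e_n$ be bounded and orthonormal in $L^2([0,1]\times\R)$. Put $\xi_j=W(e_j)$ and $\eta_j=\int_0^1e_j(r,X_r)\,\ud r$. Then
\begin{equation}\label{E:FK}
\E[A_\Gamma(x,y)\mid\xi_1,\dots,\xi_n]=\int_\Gamma\exp\Big(\sum_{j=1}^n\big(\lambda\xi_j\eta_j-\tfrac12\lambda^2\eta_j^2\big)\Big)\,\ud\mathbf P_{x,y}.
\end{equation}
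In particular, $A_\Gamma(x,y)\ge0$ a.s.
\end{alemma}

\begin{proof}
Let $\phi$ belong to the span of the $e_j$. By orthogonality of the Wiener chaoses,
\[
\E\big[A_\Gamma(x,y)\,e^{W(\phi)-\|\phi\|_{L^2}^2/2}\big]=\sum_{k\ge0}\lambda^k\int f_k^\Gamma\,\phi^{\otimes k}=\int_\Gamma\exp\Big(\lambda\int_0^1\phi(r,X_r)\,\ud r\Big)\,\ud\mathbf P_{x,y},
\]
where the middle integrals are over ordered times. A Gaussian computation gives the same value when $A_\Gamma(x,y)$ is replaced by the right side of \eqref{E:FK}. The variables $e^{W(\phi)}$ are total among square integrable functions of $\xi_1,\dots,\xi_n$, so \eqref{E:FK} holds. Nonnegativity follows by martingale convergence along an orthonormal basis of bounded functions.
\end{proof}

The last lemma is a version of the negative moment bound of \cite{CK} that is uniform in the endpoint. Moreno Flores \cite{MF} proved such bounds for $a=2$ by Gaussian concentration. We use Ehrhard's inequality instead, in the manner of Paouris and Valettas \cite{PV}.

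\begin{alemma}\label{A:Neg}
For every $s>0$, $\ \sup_{y\ge0}\E\big[(\br{y}^{1+a}A_1(0,y))^{-s}\big]<\infty$.
\end{alemma}

\begin{proof}
Let $y\ge0$ and $Y=A_1(0,y)/G(1,y)$. Fix an orthonormal basis $(e_j)$ of bounded functions, and let $Y_n=\E[Y\mid\xi_1,\dots,\xi_n]$. By \eqref{E:G} and Lemma \ref{A:L2}, $\E Y_n=1$ and $\E Y_n^2\le C_0$, where $C_0\ge1$ does not depend on $n$ or $y$.

By \eqref{E:FK} and H\"older's inequality, $\log Y_n$ is a convex function of the standard Gaussian vector $(\xi_1,\dots,\xi_n)$. Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Eh} states that $\Phi^{-1}$ of the standard Gaussian measure is concave under Minkowski combinations of convex sets. Applied to sublevel sets, it shows that
\[
\psi(r):=\Phi^{-1}\big(P(\log Y_n\le r)\big)
\]
is concave. The Paley-Zygmund and Markov inequalities give
\[
\psi(-\log2)\le\Phi^{-1}\Big(1-\frac1{4C_0}\Big)<\Phi^{-1}\Big(1-\frac1{8C_0}\Big)\le\psi\big(\log(8C_0)\big).
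\]
By concavity, $\psi(-r)\le C-cr$ for $r\ge\log2$, with constants depending only on $C_0$. Hence $P(Y_n\le e^{-r})\le Ce^{-cr^2}$ for $r\ge0$, and $\E[Y_n^{-s}]\le C_s$. Since $Y_n\to Y$ a.s., Fatou's lemma and \eqref{E:G} finish the proof.
\end{proof}

\end{document}
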